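# Summation of the planar Ising model in a magnetic field by factorial series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at every temperature below the critical one, the expansions in the magnetic field of the pressure and of all local correlations of the square-lattice Ising model are Borel summable, and that their sums are the physical quantities. The Borel transforms are holomorphic inside a parabola, which is explicit in terms of the Wulff shape and the spontaneous magnetisation. As a consequence, the model in any field $h$ with $\Re h>0$ is given by convergent factorial series whose coefficients involve only the zero-field model.

## 1. Introduction

The behaviour of an isotherm at its condensation point has been debated for decades. The droplet theories of Andreev, Fisher and Langer [An, Fi, La] predicted that the Taylor series of the Ising pressure at zero field diverges below the critical temperature. Isakov [Is] proved this at low temperature, and Friedli and Pfister [FP] extended his theorem to a large class of models. In the plane the $k$-th coefficient then grows roughly like $k!$. Stopping at the smallest term gives an approximation, and leaves open whether the series determines the pressure at all.

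The question has a particular interest in two dimensions. There the zero-field model is solved [MW] and the model in a field is not; see [MM], and [LT] for recent obstructions to a solution of Onsager's type. The singularity has been studied by transfer matrices and by field theory [Ru, FZ]. Ott [Ot] proved that the pressure is analytic away from the transition line, and D'Alimonte and Gassmann [DG] obtained uniform analyticity of local observables in the temperature. To our knowledge, Borel summability in the field has not been established at any temperature below the critical one.

The plane is also a borderline case. The Lee–Yang theorem gives holomorphy only for $\Re h>0$, which is too little for Watson's theorem. On this half-plane $e^{-1/h}$ is bounded, and it is invisible to Gevrey-1 estimates on the real axis. One therefore needs Nevanlinna's fine summation [Ne, So], in which the Borel transform is controlled only on a half-strip. Delabaere and Rasoamanana [DR] showed how to make such information effective: the classical substitution $e^{-\zeta}$ turns a half-strip into a disc, and Cauchy's inequalities then bound the remainder of a convergent factorial series.

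We apply this method to the Ising model and obtain two results, both valid at every subcritical temperature. First, the pressure and all local correlations are the Borel sums of their zero-field expansions. Second, they are the sums of explicit factorial series, which converge on the whole Lee–Yang half-plane.

Section 2 collects the known results that we use. Section 3 gives a criterion of fine summation. Section 4 contains the main estimates, which control complex fields up to and slightly beyond the imaginary axis, without any low-temperature assumption. The two results are Theorems 5.1 and 5.2, and two examples follow them.

We treat only the square lattice. We neither use nor prove divergence of the series, and we do not continue the free energy to the metastable side. The domains and exponents below are explicit, but the constant in front of the error bound is not.

## 2. Classical results

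**Notation 2.1.** Throughout:

- We fix $\beta>\beta_c=\frac12\ln(1+\sqrt2)$. Positive constants $C,c$ may depend on $\beta$ and on fixed auxiliary parameters, but never on the volume. Lattice distances are taken in the supremum norm.
- The spontaneous magnetisation is $m=(1-\sinh^{-4}2\beta)^{1/8}$. The Wulff shape [ABSZ] is
$$\mathcal W=\Big\{(x,y):\ \cosh x+\cosh y\le \frac{\cosh^2 2\beta}{\sinh 2\beta}\Big\}.$$
Writing $|\mathcal W|$ for its area, we put
$$w=2\sqrt{|\mathcal W|},\qquad A=\frac{w^2}{8m}=\frac{|\mathcal W|}{2m}.$$
- The Borel transform of $\sum a_kh^k$ is $\tilde f(\zeta)=\sum_{k\ge1}a_k\zeta^{k-1}/(k-1)!$.
- For $R>0$, let $\Pi_R=\{\zeta:|\zeta|-\Re\zeta<2R\}$ be the interior of the parabola with focus $0$ and vertex $-R$.
- We put $\Delta=\{-\ln(1-\xi):|\xi|<1\}$.

If $x+iy\in\Delta$, then $e^{-x}<2\cos y$, so $x>-\ln2+y^2/2$. Since $\Pi_R=\{x+iy:x>-R+y^2/4R\}$, we have
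$$\lambda\Delta\subset\Pi_{\lambda\ln 2}\qquad(\lambda>0).\tag{2.1}$$

### 2.1. Summation by factorial series

The first assertion below is classical. The second is the effective estimate of [DR].

**Theorem 2.1** ([DR, Theorem 3.1]). *Let $g$ be holomorphic on $\Delta$ with $|g(\zeta)|\le Ke^{B|\zeta|}$, where $B>0$. Write $g(-\ln(1-\xi))=\sum b_n\xi^n$. For $\Re z>\max(B,1)$,*
$$\int_0^\infty g(\zeta)e^{-z\zeta}\,d\zeta=\sum_{n\ge0}\frac{n!\,b_n}{z(z+1)\cdots(z+n)},$$
*and the series converges absolutely. For $\Re z>B$, the integral differs from the sum of the first $N\ge1$ terms by at most*
$$\frac{K}{B^B}\,\frac{(N+B)^{N+B}}{N^N}\,\frac{N!}{|z(z+1)\cdots(z+N-1)|\,(\Re z-B)}.$$

### 2.2. The Ising model

We place the spins $\sigma_s=\pm1$ on the unit squares $s$ of $\mathbb Z^2$, with weight $\exp(\beta\sum\sigma_s\sigma_{s'}+\sum h_s\sigma_s)$. For a finite set $Q$ of squares, $Z_Q^\pm$ are the partition functions with $\pm$ boundary condition. In a constant field $h$, the pressure is $P(h)=\lim|Q|^{-1}\ln Z_Q^+$, and $\langle F\rangle_h$ is the limiting expectation of a local function $F$. Limits are taken along boxes.

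**Theorem 2.2** ([LY, LP]). *If $\Re h_s>0$ for all $s$, then $Z_Q^+\ne0$ and $|Z_Q^-|\le|Z_Q^+|$. The limits defining $P(h)$ and $\langle F\rangle_h$ are locally uniform in $\Re h>0$.*

The inequality is the Lee–Yang theorem applied with the boundary collapsed to a single spin, whose field is then varied.

**Theorem 2.3** ([Io]; [DKS] at low temperature). *Consider the zero-field model in an $N\times N$ box with plus boundary condition. For every sufficiently small $\tau>0$,*
$$\limsup_{N\to\infty}\frac1N\ln\mathbb P\Big(\sum_s\sigma_s\le m(1-2\tau)N^2\Big)\le-w\sqrt\tau.$$

### 2.3. The random-cluster representation

A *polymer* $\gamma$ is a finite connected subgraph of $\mathbb Z^2$, possibly a single vertex, some of whose bounded faces are *marked*. It has $|\gamma|$ vertices and $e(\gamma)$ edges. Its bounded faces have total area $V(\gamma)$, and its marked faces have total area $b(\gamma)$. Thus $b\le V\le|\gamma|^2$.

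A *weight* is a complex function $\theta$ on polymers, equal to $1$ on single vertices. For a finite $\Lambda\subset\mathbb Z^2$ and $v=(e^{2\beta}-1)^{-1}$, set
$$\Xi_\Lambda(\theta)=\sum_\Gamma\prod_{\gamma\in\Gamma}v^{e(\gamma)}\theta(\gamma),\qquad r^\theta_\Lambda(x)=\frac{\Xi_{\Lambda\setminus x}(\theta)}{\Xi_\Lambda(\theta)}.$$
The sum runs over the families $\Gamma$ of polymers whose vertex sets partition $\Lambda$.

The weight $\theta=1$ defines a probability $\mathbb P_\Lambda$. Its edges follow the free random-cluster measure with $q=2$ and the subcritical parameter $p=1-\tanh\beta$. Its faces are marked by fair coins. Given that $\gamma$ is present, the other polymers have law $\mathbb P_{\Lambda\setminus\gamma}$. The number $r^1_\Lambda(x)$ is the probability that $x$ is isolated, so it is at least $(1-p)^4$.

Put $\sigma_s=-1$ when $s$ lies in an odd number of marked faces, and $\sigma_s=1$ otherwise. Say that $\Lambda$ *has no holes* if its cycles surround only vertices of $\Lambda$. In that case $\sigma$ is the zero-field Ising model, with plus boundary condition, on the squares whose four corners lie in $\Lambda$. Indeed, the markings of a cluster correspond bijectively to its even subgraphs. Summing $v^{|\omega|}$ over the edge sets $\omega$ containing an even subgraph $E$ gives a constant times $e^{-2\beta|E|}$; see [GJ].

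Let $\gamma_x$ be the polymer containing $x$. Let $\phi$ be the infinite-volume random-cluster measure and $\mathcal C$ the cluster of the origin. We use four standard facts.

- **(a)** If $g\ge0$ is an increasing, translation-invariant function of the underlying graph, then $\mathbb E_\Lambda g(\gamma_x)\le\phi[g(\mathcal C)]$.
- **(b)** $\phi(|\mathcal C|\ge n)\le Ce^{-cn}$.
- **(c)** If $\Lambda$ and $\Lambda'$ coincide within distance $j$ of $x$, then $|r^1_\Lambda(x)-r^1_{\Lambda'}(x)|\le Ce^{-cj}$.
- **(d)** $|\mathbb E_\Lambda\sigma_s-m|\le Ce^{-c\,d(s,\Lambda^c)}$.

For (a) and (b), see [Gr, Hu]. Facts (c) and (d) follow by the usual monotone coupling from exponential decay under wired boundary conditions [DRT]. For (d), note that $\mathbb E_\Lambda\sigma_s$ is the probability that no open circuit surrounds $s$.

## 3. A criterion of fine Borel summation

In this section $f$ is holomorphic for $\Re h>0$. We assume that there are $h_0,\rho,\kappa,K>0$, a constant $q_0$, and functions $q_n$ holomorphic on
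$$\Omega_n=\{|h|<h_0,\ \Re h>-\rho/\sqrt n\}\qquad(n\ge1),$$
such that
$$|q_n|\le Ke^{-\kappa\sqrt n}\ \text{ on }\Omega_n,\qquad f=\sum_{n\ge0}q_n\ \text{ on }\{|h|<h_0,\ \Re h>0\}.\tag{3.1}$$
We apply Nevanlinna's inversion formula to each term.

Fix $R<\kappa\rho$. Decreasing $h_0$ and $\rho$ slightly, we may assume that (3.1) holds on the closures and that still $R<\kappa\rho$. By Cauchy's inequalities, $q_n^{(k)}=O(n^{k/2}e^{-\kappa\sqrt n})$ on $\{|h|\le h_0/2,\ \Re h\ge0\}$. The Taylor coefficients
$$a_k=\frac{f^{(k)}(0^+)}{k!}=\sum_n\frac{q_n^{(k)}(0)}{k!}$$
therefore exist. The Borel transform of $q_n$ is
$$\tilde q_n(\zeta)=\frac1{2\pi i}\oint_{\partial\Omega_n}q_n(h)e^{\zeta/h}\,\frac{dh}{h^2}.\tag{3.2}$$

Let $\zeta\in\Pi_R$. The straight part of the contour lies on $\Re h=-r$, with $r=\rho/\sqrt n$. There $1/h$ lies on the circle of centre $-1/(2r)$ and radius $1/(2r)$, so
$$\Re\frac\zeta h\le\frac{|\zeta|-\Re\zeta}{2r}<\frac{R\sqrt n}{\rho}.\tag{3.3}$$
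On the circular part, $\Re(\zeta/h)\le|\zeta|/h_0$. On the whole contour, $|h|^{-2}\le Cn$. Hence
$$|\tilde q_n(\zeta)|\le Cn\,e^{-(\kappa-R/\rho)\sqrt n}\,e^{|\zeta|/h_0}.$$
It follows that $\tilde f=\sum_{n\ge1}\tilde q_n$ is holomorphic on $\Pi_R$.

For real $h\in(0,h_0)$, Fubini's theorem and the residue theorem give
$$\int_0^\infty\tilde q_n(\zeta)e^{-\zeta/h}\,d\zeta=\frac1{2\pi i}\oint_{\partial\Omega_n}\frac{h\,q_n(h')}{h'(h'-h)}\,dh'=q_n(h)-q_n(0).$$
Summing over $n$ shows that $f(h)-a_0$ is the Laplace transform of $\tilde f$ for these $h$.

We now improve the growth bound, using the holomorphy of $f$ on the whole half-plane. Let $0<B<1/h_0$. All the contours (3.2) contain the arc of $|h|=h_0$ on which $\Re(1/h)\ge B$. On this arc we sum over $n$ under the integral sign, obtaining $f-q_0$. We then deform it into the arc of the circle $\Re(1/h)=B$ which has the same endpoints and lies in $|h|\ge h_0$. The new arc is a compact subset of $\Re h>0$.

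On the new arc, and on what remains of the circular parts, we have $\Re(1/h)\le B$ and $|1/h|\le1/h_0$. On $\Pi_R$ we have $\Re\zeta>-R$ and $|\Im\zeta|\le2\sqrt{R|\zeta|}$. On these arcs, therefore,
$$\Re\frac\zeta h\le B|\zeta|+\frac{R+2\sqrt{R|\zeta|}}{h_0}.$$
By (3.3), the straight parts contribute a bounded amount. Thus $\tilde f=O(e^{2B|\zeta|})$ on $\Pi_R$, with $B$ as small as we like. The Laplace integral consequently converges for all $\Re h>0$, and the identity above extends analytically. We have proved the following.

**Theorem 3.1.** *Under hypothesis (3.1), the Borel transform $\tilde f$ of the Taylor series of $f$ at $0^+$ extends holomorphically to $\Pi_{\kappa\rho}$. For all $R<\kappa\rho$ and $B>0$, it is $O(e^{B|\zeta|})$ on $\Pi_R$. Moreover,*
$$f(h)=a_0+\int_0^\infty\tilde f(\zeta)e^{-\zeta/h}\,d\zeta\qquad(\Re h>0).$$

## 4. Complex perturbations of the zero-field model

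We shall verify (3.1) by switching on the field in droplets of increasing area. This ordering is the one used in [Is, FP]. Near $\beta_c$ the polymer gas is not dilute, so the usual cluster expansion is unavailable. We perturb around $\theta=1$ instead of $\theta=0$.

### 4.1. The cost of a droplet

**Lemma 4.1.** *As $n\to\infty$, $\ \phi(V(\mathcal C)\ge n)\le e^{-(w-o(1))\sqrt n}$.*

*Proof.* By (b), choose $L$ such that $\phi(|\mathcal C|>L\sqrt n)\le Ce^{-w\sqrt n}$. It remains to consider clusters $D\ni0$ with $|D|\le L\sqrt n$ and $V(D)\ge n$.

Let $\Lambda$ be the centred box of side $N=2\lceil L'\sqrt n\rceil$, where $L'\ge2L$ is a large constant. The probability that $D$ is a cluster equals a factor depending only on $D$, times $|D|$ ratios $r^1$ obtained by removing its vertices one at a time. By (c), its values under $\phi$ and $\mathbb P_\Lambda$ differ by a factor $1+o(1)$, uniformly in $D$. We may thus work under $\mathbb P_\Lambda$.

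The boundary lengths of the faces of $D$ add up to at most $4|D|$, and a face of boundary length $\ell$ has area at most $\ell^2$. The faces with $\ell\le n^{1/4}$ therefore have total area at most $4Ln^{3/4}$. There are at most $4Ln^{1/4}$ other faces. With conditional probability $e^{-o(\sqrt n)}$ all of these are marked, and then $b(\gamma_0)\ge n-o(n)$.

Given $\gamma_0=\gamma$, the mean of $\sigma_s$ is $\pm\mathbb E_{\Lambda\setminus\gamma}\sigma_s$, with the minus sign on the marked faces of $\gamma$. By (d), the conditional mean of $\sum\sigma_s$ is $m(N^2-2b(\gamma))+O(N)$.

Fix a small $\varepsilon>0$. Since $\sum\sigma_s\ge-N^2$, Markov's inequality shows that the event
$$\sum_s\sigma_s\le m\big(N^2-2(1-\varepsilon)n\big)$$
has conditional probability bounded below, for large $n$. Apply Theorem 2.3 with $\tau=(1-2\varepsilon)/(4L'^2)$, and let $\varepsilon\to0$. ∎

Fix $\delta\in(0,\frac12)$. By Lemma 4.1, (b) and Hölder's inequality, there is $\alpha\in(0,\frac12)$ such that
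$$\Theta(\gamma)=\exp\Big((1-\delta)w\sqrt{V(\gamma)}+\alpha|\gamma|\Big)\quad\text{satisfies}\quad M:=\phi\big[\Theta(\mathcal C)e^{2\alpha|\mathcal C|}\big]<\infty.$$
The function $\Theta$ is increasing in the underlying graph. We measure differences of weights in the norm
$$\|u\|=\sup_\gamma\frac{|u(\gamma)|}{\Theta(\gamma)}.$$

### 4.2. A ball without zeros

The next proposition is a finite-size argument in the spirit of [DS]. The closest earlier statement is the complex finite-energy bound of [DG], which concerns perturbations of $p$. Here we must allow weights that grow with the enclosed area.

**Proposition 4.1.** *There is $\eta>0$ such that, whenever $\|\theta-1\|<\eta$ and $x\in\Lambda$,*
$$\Xi_\Lambda(\theta)\ne0,\qquad\Big|\frac{r^\theta_\Lambda(x)}{r^1_\Lambda(x)}-1\Big|\le\alpha.$$

*Proof.* Let $K\ge1/\alpha$ be a large even integer, and let $\eta\le1/K$. The constants $C,c$ in this proof do not depend on $K$.

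Fix a finite set $\Lambda_0$. Call $\theta$ *good* if the two conclusions hold for all $\Lambda\subset\Lambda_0$, with $1/K$ in place of $\alpha$. The weight $1$ is good. Goodness implies $|\Xi_\Lambda(\theta)|\ge e^{-|\Lambda|/K}\Xi_\Lambda(1)$, so it is a closed condition. We show that a good weight in the ball satisfies the bound with $1/(2K)$. The good weights then form an open and closed subset of the ball, and hence all of it.

Let $\theta$ be good, and let $x\in\Lambda\subset\Lambda_0$. Let $T$ be the set of vertices of $\Lambda$ at distance exactly $K$ from $x$, so that $|T|\le8K$. Classify configurations by the family $\mathcal D$ of polymers meeting $T$, and let $S$ be the union of their vertex sets. The numbers
$$\pi^\theta(\mathcal D)=\frac{\Xi_{\Lambda\setminus S}(\theta)}{\Xi_\Lambda(\theta)}\prod_{\gamma\in\mathcal D}v^{e(\gamma)}\theta(\gamma)$$
add up to $1$, and $\pi^1$ is the law of $\mathcal D$ under $\mathbb P_\Lambda$. Removing the vertices of $S$ one at a time gives
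$$|\pi^\theta(\mathcal D)|\le\pi^1(\mathcal D)\prod_{\gamma\in\mathcal D}g(\gamma),\qquad g(\gamma)=(1+\eta\Theta(\gamma))\,e^{|\gamma|/K}.\tag{4.1}$$

Let $I$ be the set of vertices of $\Lambda\setminus S$ at distance less than $K$ from $x$. No edge joins $I$ to the rest of $\Lambda\setminus S$. Put $Y(\mathcal D)=r^\theta_I(x)$ if $x\notin S$, and $Y(\mathcal D)=0$ otherwise. Then
$$r^\theta_\Lambda(x)-r^1_\Lambda(x)=\sum_{\mathcal D}\pi^\theta(\mathcal D)\big(Y(\mathcal D)-r^1_\Lambda(x)\big).\tag{4.2}$$

Up to translation, there are finitely many possible pairs $(I,x)$. Once $K$ is fixed, we can therefore choose $\eta$ so small that $|r^\theta_I(x)-r^1_I(x)|\le e^{-K}$ for all of them.

If every polymer of $\mathcal D$ has at most $K/2$ vertices, then $I$ and $\Lambda$ coincide within distance $K/2$ of $x$. In that case (c) gives $|Y-r^1_\Lambda(x)|\le Ce^{-cK}$. In every case, $|Y-r^1_\Lambda(x)|\le3$.

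Next,
$$1\le G:=\phi[g(\mathcal C)]\le\phi\big[e^{|\mathcal C|/K}\big]+\eta M\le1+C/K.$$
Reveal the polymers meeting $T$ one after another, applying (a) at each step. This gives
$$\mathbb E_\Lambda\prod_{\gamma\in\mathcal D}g(\gamma)\le G^{8K}\le C.$$
If we begin with the polymer of a given $y\in T$, the same argument gives
$$\mathbb E_\Lambda\Big[\mathbf 1_{|\gamma_y|>K/2}\prod_{\gamma\in\mathcal D}g(\gamma)\Big]\le G^{8K}\,\phi\big[g(\mathcal C);\,|\mathcal C|>K/2\big]\le Ce^{-\alpha K/2}.$$
By (4.1) and (4.2),
$$|r^\theta_\Lambda(x)-r^1_\Lambda(x)|\le Ce^{-cK}+CKe^{-\alpha K/2}.$$
For large $K$, the right side is less than $(1-p)^4/(2K)$. The choices of $K$ and $\eta$ do not depend on $\Lambda_0$. ∎

On the ball $\|\theta-1\|<\eta$ we can now define the holomorphic function
$$\mathcal L_\Lambda(\theta)=\ln\frac{\Xi_\Lambda(\theta)}{\Xi_\Lambda(1)},\qquad\mathcal L_\Lambda(1)=0.$$
For a finite set $X$ of squares, let $\mathcal E_X$ be the space of functions $u$ of finite norm that are supported on polymers having a square of $X$ in a marked face.

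**Lemma 4.2.**

1. *We have $|\mathcal L_\Lambda|\le|\Lambda|$ on the ball. For $\|\theta-1\|\le\eta/2$, the first two differentials of $\mathcal L_\Lambda$ have norm at most $C|\Lambda|$.*
2. *If $u\in\mathcal E_X$ and both $\theta$ and $\theta+u$ lie in the ball, then $|\mathcal L_\Lambda(\theta+u)-\mathcal L_\Lambda(\theta)|\le C_X\|u\|$, where $C_X$ does not depend on $\Lambda$.*

*Proof.* For the first assertion, remove the vertices of $\Lambda$ one at a time, and then use Cauchy's inequalities.

For the second, Proposition 4.1 gives, at every point of the ball,
$$|D\mathcal L_\Lambda(\theta)u|=\Big|\sum_\gamma u(\gamma)v^{e(\gamma)}\frac{\Xi_{\Lambda\setminus\gamma}(\theta)}{\Xi_\Lambda(\theta)}\Big|\le\sum_\gamma|u(\gamma)|\,e^{\alpha|\gamma|}\,\mathbb P_\Lambda(\gamma\text{ is present}).$$
A polymer surrounding $s$ has a vertex within distance $|\gamma|$ of $s$. By (a), the last sum is at most
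$$\|u\|\sum_{s\in X}\sum_{x\in\mathbb Z^2}Me^{-\alpha d(x,s)}.$$
Integrating along the segment from $\theta$ to $\theta+u$ completes the proof. ∎

### 4.3. The field as a polymer weight

Fix a finite, possibly empty, set $X$ of squares. For $h\in\mathbb C$ and $t\in\mathbb R$, put $h_s=h+t\mathbf 1_X(s)$. For $\Lambda$ without holes, set
$$W_\Lambda(h,t)=\Xi_\Lambda(1)\;\mathbb E_\Lambda\exp\Big(-\sum_sh_s(1-\sigma_s)\Big).$$

Let $H$ be a bounded face of a polymer, of area $|H|$, and let $H^\circ$ be the set of vertices in its interior. This set has no holes, and $|H^\circ|\le|H|$. Every polymer $\gamma'$ in $H^\circ$ has $b(\gamma')<|H|$. As in Pirogov–Sinai theory [PS], define
$$\theta_{h,t}(\gamma)=\prod_{H\text{ marked}}\exp\Big(-2\sum_{s\in H}h_s\Big)\frac{W_{H^\circ}(-h,-t)}{W_{H^\circ}(h,t)}.\tag{4.3}$$

Decompose a configuration according to its outermost polymers. An unmarked face $H$ contributes $W_{H^\circ}(h,t)$. In a marked face the spins are reversed, so it contributes $W_{H^\circ}(h,t)$ times the corresponding factor of (4.3). Induction on $|\Lambda|$ gives the identity of meromorphic functions
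$$W_\Lambda(h,t)=\Xi_\Lambda(\theta_{h,t}).\tag{4.4}$$
Note also that $\theta_{h,t}(\gamma)=\theta_{h,0}(\gamma)$ unless a marked face of $\gamma$ contains a square of $X$.

The estimate we need is
$$|\theta_{h,t}(\gamma)|\le2\exp\Big(\frac w2\sqrt{b(\gamma)}+\frac\alpha2|\gamma|\Big).\tag{4.5}$$

**Remark 4.1.** Given $\varepsilon>0$, if $h_0$ and $t_0$ are small enough, then for $|h|<h_0$ and $|t|\le t_0$ the bound (4.5) implies
$$|\theta_{h,t}(\gamma)-1|\le\varepsilon\,\Theta(\gamma).$$
Indeed, the right side of (4.5) is at most $2e^{-\alpha|\gamma|/2}\Theta(\gamma)$, which settles all sufficiently large polymers. The other polymers give only finitely many distinct functions of $(h,t)$. Each of these is continuous at $(0,0)$, with value $1$ there.

From now on, $\Omega_n$ is the domain of Section 3 with $\rho=w/(4m)$.

**Proposition 4.2.** *There are $h_0,t_0>0$ with the following property. For $t\in\{0,t_0\}$, $n\ge1$ and $b(\gamma)\le n$, the function $h\mapsto\theta_{h,t}(\gamma)$ is holomorphic on $\Omega_n$. On this domain it satisfies (4.5) and*
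$$|\theta_{h,t}(\gamma)-1|\le\tfrac\eta8\,\Theta(\gamma).$$

*Proof.* By Remark 4.1, it suffices to prove holomorphy and (4.5). We may assume $b=b(\gamma)\ge1$.

Each factor of (4.3) is a ratio $Z_Q^-/Z_Q^+$, multiplied by $e^{-2h_s}$ for the squares $s\in H\setminus Q$. For $\Re h>0$ and $t\ge0$, Theorem 2.2 therefore gives holomorphy and $|\theta_{h,t}|\le1$. It remains to treat
$$U_b=\{|h|<h_0,\ |\Re h|<\rho/\sqrt b\}.$$

*The case $t=0$.* Write $\theta_h=\theta_{h,0}$, and use a prime for $\partial_h$. Differentiating (4.3) at $0$ gives
$$\theta_0'(\gamma)=-2\sum_{H\text{ marked}}\ \sum_{s\in H}\mathbb E_{H^\circ}\sigma_s.$$
Thus $|\theta_0'|\le2b$, and (d) gives $|\theta_0'+2mb|\le C_1|\gamma|$ for a constant $C_1$.

Put $\varepsilon_0=\min(1,\alpha/(4\rho))$. We prove by induction on $b$ that, on $U_b$, the functions $W_{H^\circ}(\pm h,0)$ of the marked faces do not vanish, and
$$\Big|\frac{\theta_h'(\gamma)}{\theta_h(\gamma)}+2mb\Big|\le C_1|\gamma|+\varepsilon_0b.\tag{4.6}$$

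We first record what (4.6) implies. On the imaginary axis, $|\theta_h|=1$ by complex conjugation. Integrate (4.6) horizontally from that axis. If $C_1h_0\le\alpha/4$, we obtain
$$\ln|\theta_h(\gamma)|\le(2m+\varepsilon_0)\rho\sqrt b+C_1h_0|\gamma|\le\frac w2\sqrt b+\frac\alpha2|\gamma|.\tag{4.7}$$
Also $|\theta_h'|\le(3+C_1)|\gamma|^2|\theta_h|$, so the argument of Remark 4.1 applies to the derivative too. For any prescribed $\varepsilon\le\eta/2$ and sufficiently small $h_0$, (4.6) thus implies
$$|\theta_h(\gamma)-1|+|\theta_h'(\gamma)-\theta_0'(\gamma)|\le\varepsilon\,\Theta(\gamma).\tag{4.8}$$

Now let $H$ be a marked face of $\gamma$, and let $h\in U_b$. By induction, (4.8) holds at $\pm h$ for every polymer in $H^\circ$. These are the only polymers on which $\mathcal L=\mathcal L_{H^\circ}$ depends, and we take norms over them. By (4.4) and Proposition 4.1, $W_{H^\circ}(\pm h,0)\neq0$.

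Put $\ell_H(h)=\mathcal L(\theta_h)$. Since $\|\theta_0'\|\le C$, Lemma 4.2 gives
$$|\ell_H'(h)-\ell_H'(0)|\le\big|\big(D\mathcal L(\theta_h)-D\mathcal L(1)\big)\theta_0'\big|+\big|D\mathcal L(\theta_h)(\theta_h'-\theta_0')\big|\le C_2\,\varepsilon|H|.$$
Here $C_2$ does not depend on $\varepsilon$ or $h_0$. Finally,
$$\frac{\theta_h'(\gamma)}{\theta_h(\gamma)}=-\sum_{H\text{ marked}}\big(2|H|+\ell_H'(h)+\ell_H'(-h)\big),$$
which differs from its value at $h=0$ by at most $2C_2\varepsilon b$. Choose $\varepsilon\le\varepsilon_0/(2C_2)$, and then choose $h_0$. This closes the induction.

*The case $t=\pm t_0$.* Choose a new $\varepsilon\le\eta/8$ with $4|X|C_X\varepsilon\le1/3$. Decrease $h_0$, and choose $t_0$, so that Remark 4.1 applies and $2|X|t_0\le1/3$. We prove holomorphy and (4.5) on $U_b$ by induction on $b$, for both signs of $t$ together.

For the polymers inside a marked face $H$, the induction hypothesis and Remark 4.1 give $\|\theta_{\pm h,\pm t}-\theta_{\pm h,0}\|\le2\varepsilon$. By (4.4) and Lemma 4.2,
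$$\frac{W_{H^\circ}(\pm h,\pm t)}{W_{H^\circ}(\pm h,0)}=e^{z_\pm},\qquad|z_\pm|\le2C_X\varepsilon.$$
These ratios equal $1$ unless $H$ contains a square of $X$, which happens for at most $|X|$ faces. Hence $\theta_{h,t}(\gamma)$ is holomorphic, and
$$|\theta_{h,t}(\gamma)|\le e^{2|X|t_0+4|X|C_X\varepsilon}\,|\theta_{h,0}(\gamma)|\le2|\theta_{h,0}(\gamma)|.$$
Together with (4.7), this proves (4.5). ∎

## 5. Summation of the Ising model by factorial series

### 5.1. Fine Borel summation

Let $f(h)$ be either $P(h)$ or $\langle F\rangle_h$, with $F$ a local function. Let $f_Q$ be the corresponding quantity in a box $Q$ with plus boundary condition. For $k\ge1$, the derivatives $f_Q^{(k)}(0)$ are zero-field cumulants. With $M_Q=\sum_{s\in Q}\sigma_s$ repeated $k$ times, they are, respectively,
$$|Q|^{-1}\langle M_Q;\dots;M_Q\rangle_{Q,0}\qquad\text{and}\qquad\langle F;M_Q;\dots;M_Q\rangle_{Q,0}.$$

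**Theorem 5.1.** *Let $\beta>\beta_c$. The limits $a_k=\lim_Qf_Q^{(k)}(0)/k!$ exist and equal $f^{(k)}(0^+)/k!$. The Borel transform $\tilde f$ of $\sum a_kh^k$ extends holomorphically to $\Pi_A$, where $A=|\mathcal W|/(2m)$. For all $R<A$ and $B>0$, it is $O(e^{B|\zeta|})$ on $\Pi_R$. For every $h$ with $\Re h>0$,*
$$f(h)=a_0+\int_0^\infty\tilde f(\zeta)e^{-\zeta/h}\,d\zeta.$$

*Proof.* For $n\ge0$, let $\theta^{(n)}_{h,t}$ equal $\theta_{h,t}$ on polymers with $b\le n$, and $1$ on the others. For $n\geq 1$, $h\in\Omega_n$ and $t\in\{0,t_0\}$, Proposition 4.2 gives
$$\|\theta^{(n)}_{h,t}-1\|\le\frac\eta8,\qquad\|\theta^{(n)}_{h,t}-\theta^{(n-1)}_{h,t}\|\le3e^{-\kappa\sqrt n},\qquad\kappa=\Big(\frac12-\delta\Big)w.\tag{5.1}$$
The second bound follows from (4.5), because the two weights differ only where $V\ge b=n$.

Let $\Lambda$ be the set of vertices of a box $Q$. For the pressure, take $X=\emptyset$ and set
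$$\Phi_n^\Lambda(h)=|Q|^{-1}\mathcal L_\Lambda\big(\theta^{(n)}_{h,0}\big).$$
For the observable $F_X=\exp\big(-t_0\sum_{s\in X}(1-\sigma_s)\big)$, set
$$\Phi_n^\Lambda(h)=\exp\Big(\mathcal L_\Lambda\big(\theta^{(n)}_{h,t_0}\big)-\mathcal L_\Lambda\big(\theta^{(n)}_{h,0}\big)\Big).$$

By Lemma 4.2, the maps
$$\theta\mapsto|Q|^{-1}\mathcal L_\Lambda(\theta),\qquad(\theta,u)\mapsto e^{\mathcal L_\Lambda(\theta+u)-\mathcal L_\Lambda(\theta)}$$
are holomorphic and bounded, uniformly in $\Lambda$, for $\|\theta-1\|<\eta/2$ and $u\in\mathcal E_X$ with $\|u\|<\eta/2$. By Cauchy's inequalities, they are uniformly Lipschitz when both norms are at most $\eta/4$. In both cases (5.1) therefore gives
$$q_n^\Lambda:=\Phi_n^\Lambda-\Phi_{n-1}^\Lambda,\qquad|q_n^\Lambda|\le Ce^{-\kappa\sqrt n}\ \text{ on }\Omega_n.$$

For fixed $\Lambda$, the sequence $\Phi_n^\Lambda$ is eventually constant. By (4.4), its final value is $f_Q(h)-f_Q(0)-h$ for the pressure, and $f_Q(h)$ for $F_X$. This holds on the right half-disc and in a neighbourhood of $0$. For the pressure, we absorb $f_Q(0)$ into $q_0^\Lambda$ and $h$ into $q_1^\Lambda$.

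By Montel's theorem, every sequence of boxes has a subsequence along which all the $q_n^\Lambda$ converge. By Theorem 2.2 and dominated convergence, their limits satisfy (3.1) for $f$. The Taylor coefficients of $f_Q$ converge along this subsequence to $f^{(k)}(0^+)/k!$. This limit does not depend on the subsequence, so the whole sequence converges.

Theorem 3.1 now applies with
$$\kappa\rho=\Big(\frac12-\delta\Big)\frac{w^2}{4m}=(1-2\delta)A.$$

For each finite $X$, the function $F_X$ is a nonzero multiple of $\prod_{s\in X}\sigma_s$ plus products over proper subsets of $X$. These functions therefore span all local observables, whatever the positive values $t_0=t_0(X)$ are. The conclusion thus holds on $\Pi_{(1-2\delta)A}$ for every $f$. Since $\delta$ is arbitrary, the theorem follows. ∎

### 5.2. The factorial series

Let ${n\brack k}$ denote the unsigned Stirling numbers of the first kind.

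**Theorem 5.2.** *Let $\beta>\beta_c$ and $0<\lambda<A/\ln2$. With $f$ and $a_k$ as in Theorem 5.1, put*
$$c_n=\sum_{k=1}^n{n\brack k}\lambda^ka_k.$$
*Then, for every $h$ with $\Re h>0$,*
$$f(h)=a_0+\sum_{n\ge1}\frac{c_n}{(1+\lambda/h)(2+\lambda/h)\cdots(n+\lambda/h)},\tag{5.2}$$
*and the series converges absolutely.*

*For every $\varepsilon>0$ there is a constant $K$, independent of $h$ and $N$, with the following property. If $\Re(\lambda/h)>\varepsilon$, the remainder after the term $n=N\ge1$ is at most*
$$\frac{K\,N^{1+\varepsilon}}{\Re(\lambda/h)-\varepsilon}\ \prod_{j=1}^N\frac{j}{|j+\lambda/h|}.\tag{5.3}$$

*Proof.* Put $g(\zeta)=\lambda e^\zeta\tilde f(\lambda\zeta)$ and $z=1+\lambda/h$. By (2.1) and Theorem 5.1, $g$ is holomorphic on $\Delta$ and is $O(e^{(1+\varepsilon)|\zeta|})$ there for every $\varepsilon>0$. Moreover,
$$\int_0^\infty g(\zeta)e^{-z\zeta}\,d\zeta=f(h)-a_0.$$
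The generating function of the Stirling numbers gives, near $\xi=0$,
$$g(-\ln(1-\xi))=\sum_{k\ge1}\lambda^ka_k\,\frac{d}{d\xi}\frac{(-\ln(1-\xi))^k}{k!}=\sum_{n\ge0}c_{n+1}\frac{\xi^n}{n!}.$$
Apply Theorem 2.1 with $B=1+\varepsilon$. It gives (5.2) for $\Re(\lambda/h)>\varepsilon$, and hence on the whole half-plane. It also gives (5.3), because $(N+B)^{N+B}/N^N=O(N^B)$. ∎

**Remark 5.1.** For fixed real $h$, the bound (5.3) is $O(N^{1+\varepsilon-\lambda/h})$. It is useful for $h<\lambda$ and improves as the field decreases. For larger fields, convergence comes from the first assertion of Theorem 2.1.

**Remark 5.2.** For $\beta<\beta_c$, the pressure is holomorphic near $h=0$ [Ot]. Hypothesis (3.1) then holds with a single term and arbitrary $\kappa$, so (5.2) holds for every $\lambda>0$. The pressure therefore has an expansion of this form at every non-critical temperature.

### 5.3. Example 1

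For the pressure, $a_0$ is Onsager's free energy and $a_1=m$. Write $\chi_k=P^{(k)}(0^+)$, so that $\chi_2$ is the zero-field susceptibility. Formula (5.2) begins
$$P(h)=P(0)+\frac{\lambda m}{1+\lambda/h}+\frac{\lambda m+\frac12\lambda^2\chi_2}{(1+\lambda/h)(2+\lambda/h)}+\frac{2\lambda m+\frac32\lambda^2\chi_2+\frac16\lambda^3\chi_3}{(1+\lambda/h)(2+\lambda/h)(3+\lambda/h)}+\cdots.$$

The admissible range of $\lambda$ is read from Notation 2.1. As $\beta\to\infty$, $A\sim8\beta^2$. As $\beta\downarrow\beta_c$, the shape $\mathcal W$ is asymptotically a disc of radius $4(\beta-\beta_c)$. Thus $A$ is of order $(\beta-\beta_c)^{15/8}$, the natural scale of the magnetic field near the critical point.

### 5.4. Example 2

Consider the simplest droplet model of the type introduced in [An, Fi],
$$f(h)=\sum_{n\ge1}e^{-w\sqrt n-2mnh}.$$
It satisfies (3.1) with $\rho=w/(4m)$ and $\kappa=w/2$, so Theorem 3.1 again gives the parabola $\Pi_A$. Comparison with an integral and Stirling's formula give
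$$(-1)^ka_k=\frac{(2m)^k}{k!}\sum_nn^ke^{-w\sqrt n}=k!\,A^{-k}e^{o(k)}.$$
By Pringsheim's theorem, $\tilde f$ is singular at $-A$. This point belongs to $\lambda\Delta$ as soon as $\lambda>A/\ln2$. The parameter $\kappa\rho$ in Theorem 3.1, and the range of $\lambda$ deduced from it, therefore cannot be enlarged under hypothesis (3.1) alone.

## References

[An] A. F. Andreev, Singularity of thermodynamic quantities at a first order phase transition point, *Sov. Phys. JETP* 18 (1964).

[ABSZ] J. E. Avron, H. van Beijeren, L. S. Schulman, R. K. P. Zia, Roughening transition, surface tension and equilibrium droplet shapes in a two-dimensional Ising system, *J. Phys. A* 15 (1982).

[DG] L. D'Alimonte, L. Gassmann, Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation, arXiv:2604.18558.

[DR] E. Delabaere, J.-M. Rasoamanana, Sommation effective d'une somme de Borel par séries de factorielles, arXiv:math/0602237.

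[DKS] R. Dobrushin, R. Kotecký, S. Shlosman, *Wulff Construction: A Global Shape from Local Interaction*, AMS, 1992.

[DS] R. Dobrushin, S. Shlosman, Completely analytical interactions: constructive description, *J. Stat. Phys.* 46 (1987).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019).

[Fi] M. E. Fisher, The theory of condensation and the critical point, *Physics* 3 (1967).

[FZ] P. Fonseca, A. Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, arXiv:hep-th/0112167.

[FP] S. Friedli, C.-É. Pfister, On the singularity of the free energy at a first order phase transition, *Comm. Math. Phys.* 245 (2004).

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[GJ] G. Grimmett, S. Janson, Random even graphs, *Electron. J. Combin.* 16 (2009).

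[Hu] T. Hutchcroft, New critical exponent inequalities for percolation and the random cluster model, *Probab. Math. Phys.* 1 (2020).

[Io] D. Ioffe, Exact large deviation bounds up to $T_c$ for the Ising model in two dimensions, *Probab. Theory Related Fields* 102 (1995).

[Is] S. N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, *Comm. Math. Phys.* 95 (1984).

[La] J. S. Langer, Theory of the condensation point, *Ann. Phys.* 41 (1967).

[LP] J. L. Lebowitz, O. Penrose, Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems, *Comm. Math. Phys.* 11 (1968).

[LY] T. D. Lee, C. N. Yang, Statistical theory of equations of state and phase transitions II, *Phys. Rev.* 87 (1952).

[LT] R. Luo, J. Tian, Droplets obstruct Onsager-type solutions of the Ising model in a magnetic field, arXiv:2610.20569.

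[MM] B. M. McCoy, J.-M. Maillard, The importance of the Ising model, arXiv:1203.1456.

[MW] B. M. McCoy, T. T. Wu, *The Two-Dimensional Ising Model*, Harvard University Press, 1973.

[Ne] F. Nevanlinna, Zur Theorie der asymptotischen Potenzreihen, *Ann. Acad. Sci. Fenn. A* 12 (1918).

[Ot] S. Ott, Weak mixing and analyticity of the pressure in the Ising model, arXiv:1905.12928.

[PS] S. A. Pirogov, Ya. G. Sinai, Phase diagrams of classical lattice systems, *Theoret. Math. Phys.* 25 (1975).

[Ru] S. B. Rutkevich, Analytic verification of the droplet picture in the two-dimensional Ising model, arXiv:cond-mat/0008033.

[So] A. D. Sokal, An improvement of Watson's theorem on Borel summability, *J. Math. Phys.* 21 (1980).
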